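\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\an}{\mathrm{an}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\title{Uniruledness and analytic collapsibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G22; Secondary 14M22, 14G17}
\keywords{Berkovich spaces, skeleta, uniruled varieties, rational chain connectedness, positive characteristic}

\begin{document}

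\begin{abstract}
Let $X$ be a uniruled variety of dimension $n$ over an algebraically closed non-archimedean field of any characteristic. We prove that every skeleton in the Berkovich analytification of $X$ collapses onto a complex of dimension less than $n$. The uniruling may be inseparable, so $X$ may be of general type. We deduce that smooth projective rationally chain connected varieties of dimension at most three have contractible analytification over every non-archimedean field, and we prove a relative version. This answers a question of Brown and Foster for smooth generic fibers of dimension at most three. We also obtain an obstruction to uniruledness in characteristic $p$ that applies to wild quotients.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{non-archimedean field} is a field $K$ that is complete for a nontrivial real valuation $v$. We assume nothing about its characteristic, residue field or value group. \emph{Varieties} are quasi-projective and geometrically integral. A variety $X$ of dimension $n$ over an algebraically closed field is \emph{uniruled} if there is a dominant rational map $B\times\PP^1\dashrightarrow X$ with $\dim B=n-1$. A projective variety is \emph{rationally chain connected} if, over every algebraically closed extension of the ground field, any two of its points lie on a connected union of rational curves. Neither definition asks for separability.

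\subsection{An entry for uniruledness}

Brown and Foster asked which geometric properties of a variety $X$ can be read from the topology of its analytification $X^{\an}$. They supplied the following answer for rational connectedness.

\medskip
\noindent\textbf{Theorem \cite{BF}.} \emph{Let $k$ be algebraically closed of characteristic $0$. A surjective morphism of smooth projective $k((t))$-varieties with rationally connected general fiber induces a homotopy equivalence of analytifications.}
\medskip

They left open whether this holds over other non-archimedean fields. Their proof builds on de Fernex, Koll\'ar and Xu \cite{dFKX}. It uses rational curves to show that the canonical class is not pseudoeffective, and then runs the minimal model program.

In characteristic $p$ the first of these steps fails. Shioda showed that the Fermat surface of degree $p^e+1$ is unirational \cite{Sh74}, and this surface has ample canonical class once $p^e>3$. So even a complete minimal model program would leave the following open.

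\begin{question}
Do rational curves constrain the homotopy type of $X^{\an}$ when the canonical class does not detect them?
\end{question}

With rational coefficients, a transfer argument shows that they do. The difficulty lies in the torsion, because a uniruling usually has degree greater than one. Our main theorem removes this difficulty in the top dimension. It concerns \emph{rational complexes}, which are compact polyhedra in $X^{\an}$ on which the valuations of rational functions are piecewise affine (Definition \ref{def:complex}). Skeleta of semistable models are examples.

\begin{theorem}\label{main}
Let $X$ be a variety of dimension $n\ge1$ over an algebraically closed non-archimedean field $K$. Suppose that $X$ is uniruled, or that $\operatorname{char}K=p>0$ and $X$ is covered by curves of $p$-rank zero.
\begin{itemize}
\item[\textbf{(i)}] Every rational complex in $X^{\an}$ collapses onto a subcomplex of dimension at most $n-1$.
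\item[\textbf{(ii)}] If $X$ is smooth, then $X^{\an}$ has the homotopy type of a finite complex of dimension at most $n-1$.
\end{itemize}
\end{theorem}

The product of $\PP^1$ with $n-1$ Tate curves shows that the bound is sharp. The nodal cubic shows that (ii) needs a hypothesis on the singularities.

The first two consequences concern the question of Brown and Foster.

\begin{corollary}\label{cor:abs}
Let $X$ be a smooth projective rationally chain connected variety of dimension at most $3$ over any non-archimedean field. Then $X^{\an}$ is contractible.
\end{corollary}

\begin{corollary}\label{cor:rel}
Let $f:X\to Y$ be a surjective morphism of smooth projective varieties over any non-archimedean field. Suppose that the geometric generic fiber is smooth, rationally chain connected and of dimension at most $3$. Then $f^{\an}$ is a homotopy equivalence.
\end{corollary}

Read in the other direction, Theorem \ref{main} is an obstruction to uniruledness. Here is a purely algebraic instance. A \emph{reflection} is a nontrivial linear map of finite order that fixes a hyperplane.

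\begin{corollary}\label{cor:quot}
Let $E$ be an elliptic curve over an algebraically closed field of characteristic $p$, with $j(E)\notin\overline{\mathbb F}_p$. Let $G\subset\mathrm{GL}_n(\Z)$ be a finite group, whose order may be divisible by $p$. Then $E^n/G$ is uniruled if and only if $G$ contains a reflection.
\end{corollary}

In characteristic $0$ this criterion follows from the work of Koll\'ar and Larsen \cite{KL}. It is false for supersingular $E$, since supersingular Kummer surfaces in odd characteristic are unirational \cite{Sh77}.

The closest earlier results on collapsing dual complexes rest on the minimal model program. Besides \cite{dFKX,BF}, they include Burke's recent work over $\mathbb C$ \cite{Bu} and Nakamura's work on log Fano pairs \cite{Na}. Obstructions to inseparable unirulings have been obtained from the action of Frobenius on cohomology by Sawin \cite{Sa}, Patakfalvi and Zdanowicz \cite{PZ}, and Patakfalvi \cite{Pa}. Church \cite{Ch} obtained an obstruction for surfaces from symmetric differentials. Our obstruction can be nonzero when $X^{\an}$ has the rational homology of a point (Example \ref{ex}).

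The proof is a maximum principle, in the spirit of the balancing condition for tropical curves. A sufficiently generic curve of a covering family meets a skeleton only in cells of dimension $n$ and $n-1$. Whenever it reaches a cell of dimension $n-1$, it continues into every adjacent $n$-cell. The analytification of a rational curve is a tree, so the curve has to stop somewhere, and it can stop only at a free face. The argument uses no differential forms and no multiplicities, which is why inseparability and torsion cause no trouble.

We do not settle the question of Brown and Foster for fibers of dimension $4$ or more. Remark \ref{rem:four} says what our method gives there.

\subsection{Organization of the paper}
Section \ref{sec:skeleta} introduces rational complexes and shows that one of them carries the homotopy type of a given smooth variety. Section \ref{sec:rcc} treats the fundamental group and rational cohomology of rationally chain connected varieties. These two sections adapt known arguments. The new step is in Section \ref{sec:curves}, where we follow a curve through a rational complex. Section \ref{sec:proofs} proves the theorem and its corollaries.

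\section{Skeleta over a general field}\label{sec:skeleta}

We use throughout that the analytification of a variety is locally contractible and has the homotopy type of a finite complex \cite[Theorems 14.2.1 and 14.4.1]{HL}. By Whitehead's theorem, a map between two such spaces is a homotopy equivalence if pullback is an equivalence on torsors under discrete groups and an isomorphism on the cohomology of local systems.

\subsection{Rational complexes}
In this subsection $K$ is algebraically closed and need not be complete. Put $\Gamma=v(K^\times)$. For a finitely generated extension $F$ of $K$, let $\Val(F)$ be the set of valuations $x:F^\times\to\R$ extending $v$, with the topology of pointwise convergence. If $F=K(X)$, this is the part of $X^{\an}$ lying over the generic point of $X$.

An affine function on $\R^N$ is \emph{rational} if its linear coefficients lie in $\Q$ and its constant term lies in $\Gamma$. Rational hyperplanes and rational polytopes are those defined by such functions. Polytopes are compact. A function is \emph{piecewise rational affine} if it is rational affine on each piece of a finite subdivision into rational polytopes.

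\begin{definition}\label{def:complex}
A \emph{rational complex} is a subset $\Sigma\subset\Val(F)$ with the structure of a finite regular cell complex, such that each closed cell $\sigma$ has the following properties.
\begin{itemize}
\item[\textbf{(i)}] For some $g_1,\dots,g_N\in F^\times$, the map $x\mapsto(x(g_1),\dots,x(g_N))$ identifies $\sigma$ with a rational polytope, and identifies the cells in $\sigma$ with its faces. We call the $g_i$ \emph{coordinates} on $\sigma$.
\item[\textbf{(ii)}] For every $g\in F^\times$, the function $x\mapsto x(g)$ is piecewise rational affine on $\sigma$.
\end{itemize}
\end{definition}

The dimension of $\Sigma$ is at most the transcendence degree $n$ of $F$. Indeed, an algebraic relation among $n+1$ functions confines their valuations to finitely many hyperplanes. An $(n-1)$-cell is \emph{free} if it is a face of exactly one $n$-cell. Removing the interiors of these two cells is an elementary collapse. It leaves a rational complex that is a deformation retract of $\Sigma$.

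\begin{lemma}\label{lem:descent}
Let $F'/F$ be a finite normal extension with automorphism group $G$. Let $\Sigma'\subset\Val(F')$ be a rational complex that is $G$-stable as a set. Then its image in $\Val(F)$ is homeomorphic to $\Sigma'/G$ and admits the structure of a rational complex.
\end{lemma}

\begin{proof}
The fibers of $\Val(F')\to\Val(F)$ are the $G$-orbits and $\Sigma'$ is compact. This gives the first assertion.

Choose a finite $G$-stable set of functions that contains coordinates on every cell. Add to it the nonzero coefficients of their characteristic polynomials over $F$. The resulting set $g_1,\dots,g_N$ defines a map $\tau:\Sigma'\to\R^N$. It is injective on each closed cell, and it is equivariant for a permutation action of $G$ on $\R^N$.

Cut each cell into rational polytopes on which $\tau$ is affine. Choose a finite $G$-stable arrangement of rational hyperplanes that contains the hyperplanes $x_i=x_j$, and such that the image of every face of every one of these polytopes is a union of cells of the arrangement. The preimage of an open cell of the arrangement is then a disjoint union of copies of it. These copies form a subdivision of $\Sigma'$. They are the connected components of the preimages, so $G$ permutes them.

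Let $\sigma$ be a closed cell of the subdivision. Its image $\tau(\sigma)$ lies in a closed chamber for the symmetric group acting on $\R^N$. If $x$ and $\gamma x$ both lie in $\sigma$, with $\gamma\in G$, it follows that $\tau(x)=\tau(\gamma x)$ and hence $x=\gamma x$. So closed cells embed in $\Sigma'/G$, which is therefore a regular cell complex.

On the interior of $\sigma$, all equalities and inequalities among the $x(g_i)$ are constant. The Newton polygons of the chosen characteristic polynomials thus have their breaks at fixed positions. Hence each $x(g_i)$ is a fixed $\Q$-linear combination of the valuations of their coefficients. These coefficients lie in $F$ and give coordinates on the image of $\sigma$. Property (ii) is inherited from $\Sigma'$.
\end{proof}

\subsection{Removing a subvariety}
The next lemma is a form of the birational invariance of the homotopy type; compare \cite[Theorem 14.2.3]{HL}. The homotopy in its proof is the one Berkovich uses for polydiscs \cite[Chapter 6]{Be90}.

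\begin{lemma}\label{lem:open}
Let $X$ be a smooth variety over a non-archimedean field and let $U\subset X$ be a dense open subset. Then the inclusion $j:U^{\an}\to X^{\an}$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
Let $W$ be an open neighborhood of a point $x\in X^{\an}$. Choose \'etale coordinates $t=(t_1,\dots,t_n)$ on a Zariski neighborhood of $x$. By the inverse function theorem, there are an affinoid neighborhood $W'$ of $x$, a closed polydisc $D$ of small radius $\varepsilon$, and an analytic map $e:W'\times D\to W$ such that
\[
e(z,0)=z,\qquad t(e(z,w))=t(z)+w.
\]
For $0\le s\le\varepsilon$, let $h_s(z)$ be the image under $e$ of the Gauss point of radius $s$ in the polydisc over the completed residue field $\mathcal H(z)$. This defines a homotopy $W'\times[0,\varepsilon]\to W$ starting at the inclusion. For $s>0$ no nonzero polynomial in $t$ vanishes at $h_s(z)$. So $h_s(z)$ lies over the generic point of $X$, and in particular in $U^{\an}$.

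The inverse systems $\{W\cap U^{\an}\}$ and $\{W\}$ are therefore isomorphic up to homotopy. It follows that $Rj_*j^*\mathcal L=\mathcal L$ for every local system $\mathcal L$, and that $j_*j^*$ is the identity on locally constant sheaves of sets. A torsor $P$ on $U^{\an}$ agrees on $W'\cap U^{\an}$ with $h_\varepsilon^*P$, which is trivial near $x$. So $P$ extends uniquely to $X^{\an}$. Whitehead's theorem now applies.
\end{proof}

\subsection{A skeleton from an alteration}

\begin{proposition}\label{prop:skeleton}
Let $X$ be a smooth variety over an algebraically closed non-archimedean field. There is a rational complex $\Sigma\subset X^{\an}$ whose inclusion is a homotopy equivalence.
\end{proposition}

\begin{proof}
Let $\overline X$ be a projective compactification of $X$. We use three results of Berkovich.

First, by de Jong's theorem in the form of \cite[Lemma 9.2]{Be99}, there is an alteration $W\to\overline X$ with an action of a finite group $G$, such that $K(W)^G$ is purely inseparable over $K(X)$ and $W$ is the smooth generic fiber of a polystable fibration on which $G$ acts.

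Second, $W^{\an}$ has a $G$-equivariant strong deformation retraction onto the skeleton $S$ of this fibration. The retraction preserves the analytification of every dense Zariski open subset \cite[\S8]{Be99}.

Third, $S$ is a compact piecewise linear space, whose charts are given by valuations of functions and on which the valuation of every nonzero function is piecewise linear \cite[\S5]{Be04}. In our terminology, $S$ is a rational complex.

Choose a dense open $U\subset X$ over which the alteration is finite, with preimage $W_U$. Then $U^{\an}=W_U^{\an}/G$ deformation retracts onto $\Sigma=S/G$. This is a rational complex by Lemma \ref{lem:descent}, and Lemma \ref{lem:open} completes the proof.
\end{proof}

\section{Rationally chain connected varieties}\label{sec:rcc}

\subsection{Covering families}
Let $X$ be a variety of dimension $n$ over an algebraically closed field $K$, and put $F=K(X)$.

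\begin{definition}
A \emph{covering family of curves} on $X$ consists of a finitely generated extension $L/K$ of transcendence degree $n-1$, a smooth projective geometrically connected curve $C$ over $L$, and a $K$-embedding $F\subset L(C)$. The \emph{$p$-rank} of the family is that of $C_{\overline L}$.
\end{definition}

The extension $L(C)/F$ is finite and may be inseparable. The variety $X$ is uniruled exactly when one can take $C=\PP^1_L$. A rationally chain connected variety of positive dimension has a rational curve through its geometric generic point, so it is uniruled \cite[IV.1.3]{Ko}.

We say that a Berkovich curve is a \emph{tree} if it is uniquely path connected.

\begin{lemma}\label{lem:tree}
Let $C$ be a smooth projective curve over an algebraically closed non-archimedean field $\Omega$. If $C$ has genus $0$, or if $\operatorname{char}\Omega=p$ and $C$ has $p$-rank $0$, then $C^{\an}$ is a tree.
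\end{lemma}

\begin{proof}
The Jacobian $J$ has a uniformization $J(\Omega)=A(\Omega)/\Lambda$, where $A$ is semiabelian and the rank of the lattice $\Lambda$ is the first Betti number of $C^{\an}$ \cite{BL}. The group $A(\Omega)$ is divisible, so $J[p](\Omega)$ surjects onto $\Lambda/p\Lambda$. Under either hypothesis $\Lambda=0$.
\end{proof}

\subsection{The fundamental group and rational cohomology}
The following proposition combines a transfer with the Euler characteristic argument that Serre used for unirational varieties \cite{Se}.

\begin{proposition}\label{prop:rational}
Let $X$ be a smooth projective rationally chain connected variety over a non-archimedean field. Then $X^{\an}$ is simply connected, and $H^i(X^{\an},\Q)=0$ for $i>0$.
\end{proposition}

\begin{proof}
Fix a closed point $x_0$ of $X$. Over an algebraic closure of $K(X)$, join the generic point to a point above $x_0$ by a chain of rational curves. Spreading out gives a dense open $U\subset X$, a finite flat surjection $g:M\to U$ with $M$ integral, and morphisms $u_1,\dots,u_r:M\times\PP^1\to X$. They satisfy $u_1(\cdot,0)=g$ and $u_i(\cdot,\infty)=u_{i+1}(\cdot,0)$, and $u_r(\cdot,\infty)$ has image $x_0$.

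The Gauss points of radii $s\in[0,\infty]$ define a continuous map $M^{\an}\times[0,\infty]\to(M\times\PP^1)^{\an}$. Composing it with the $u_i$ shows that $M^{\an}\to X^{\an}$ is null-homotopic.

Let $\widetilde X$ be the universal cover of $X^{\an}$, and let $\widetilde U$ be the preimage of $U^{\an}$ in it. By Lemma \ref{lem:open}, $\widetilde U\to\widetilde X$ is a homotopy equivalence. So $g^{\an}$ has a null-homotopic lift $\tilde g:M^{\an}\to\widetilde U$.

Over a small neighborhood of a point of $\widetilde U$, the map $\tilde g$ is a disjoint union of finite flat maps, one for each point of the fiber. Weighting each piece by its degree defines a map of sheaves $\tilde g_*\Q\to\Q$. Its composite with $\Q\to\tilde g_*\Q$ is multiplication by the total degree of $\tilde g$. This degree is locally constant and $\widetilde U$ is connected, so it is a positive constant $d$.

Summing over a fiber of $\widetilde U\to U^{\an}$ gives $d\cdot|\pi_1(X^{\an})|=\deg g$, so the fundamental group is finite. Moreover, $\tilde g^*$ is injective on rational cohomology. Since $\tilde g$ is null-homotopic, $\widetilde X$ has the rational cohomology of a point. Finally,
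\[
1=\chi(\widetilde X)=|\pi_1(X^{\an})|\cdot\chi(X^{\an}),
\]
so $\widetilde X=X^{\an}$.
\end{proof}

\section{Following a curve through a skeleton}\label{sec:curves}

\subsection{Points of large rank}
In this subsection $K$ is a \emph{countable} algebraically closed valued field with residue field $k$. Let $F/K$ be finitely generated of transcendence degree $n$, and let $\Sigma\subset\Val(F)$ be a rational complex.

For $x\in\Val(F)$, write $\kappa(x)$ for the residue field and put
\[
r(x)=\dim_\Q\big((x(F^\times)\otimes\Q)/\Gamma\big).
\]
We call $r(x)$ the \emph{rank} of $x$. It is unchanged in finite extensions. Abhyankar's inequality says that $r(x)+\operatorname{trdeg}_k\kappa(x)\le n$.

Let $\sigma$ be an $n$-cell. Choose $t_1,\dots,t_n$ among its coordinates so that $z\mapsto z(t)$ identifies $\sigma$ with a rational polytope in $\R^n$. For $x\in\sigma$, Definition \ref{def:complex}(ii) shows that $x(F^\times)\otimes\Q$ is spanned by $\Gamma$ and the $x(t_i)$. So $x$ has rank $n$ if and only if it lies on no rational hyperplane, and rank $n-1$ if and only if it lies on exactly one. There are only countably many rational hyperplanes, so $\sigma$ contains points of rank $n$.

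\begin{definition}
Let $x\in\Sigma$ have rank $n-1$. A \emph{side} at $x$ consists of an $n$-cell $\sigma$ containing $x$ and an open half-space $\{\ell>0\}$ that meets $\sigma$, where $\ell$ is a rational affine equation of the rational hyperplane through $x$.
\end{definition}

If $x$ is interior to an $n$-cell, there are two sides at $x$. If $x$ is interior to an $(n-1)$-cell, there is one side for each adjacent $n$-cell. A point of rank $n-1$ lies in no smaller cell.

Fix a side at $x$. No other rational hyperplane passes through $x$. So near $x$ the cell $\sigma$ contains the half-space $\{\ell\ge0\}$, and each function $z\mapsto z(h)$ is rational affine on this half-space. If $x(h)=0$, this function must be a multiple of $\ell$:
\begin{equation}\label{eq:nu}
z(h)=\nu(h)\,\ell(z)\qquad\text{for $z$ near $x$ with $\ell(z)\ge0$.}
\end{equation}
By continuity, $\nu(h)$ depends only on the class of $h$ in $\kappa(x)$. Since each $z$ is a valuation, $\nu$ is a valuation on $\kappa(x)$ that is trivial on $k$. It is nontrivial, because a positive multiple of $\ell$ is the valuation of a monomial $ct^a$. In particular, $\kappa(x)$ has transcendence degree $1$ over $k$.

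We will show that $\nu$ determines the side. For this we need the following finiteness theorem of Ducros.

\begin{theorem}[{\cite[Th\'eor\`eme 2.8]{Du}}]\label{thm:ducros}
Let $F$ be a finite extension of $K(t_1,\dots,t_n)$. There is a finite set $\mathcal E\subset F^\times$ with the following property. Two valuations on $F$ are equal if they agree on $\mathcal E$ and restrict to the same Gauss valuation
\[
\textstyle\sum c_at^a\longmapsto\min_a\big(v(c_a)+a\cdot\rho\big),\qquad\rho\in\R^n.
\]
\end{theorem}

A \emph{path from $x$} is a family $w_s\in\Val(F)$, for $0\le s<\varepsilon$, such that $w_0=x$ and each function $s\mapsto w_s(g)$ is affine near $0$. The slopes of the functions $w_s(h)$ with $x(h)=0$ define a valuation $\partial w$ on $\kappa(x)$.

\begin{lemma}\label{lem:path}
Let $\sigma$ be an $n$-cell and let $w$ be a path from a point $x\in\sigma$. Suppose that one of the following holds.
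\begin{itemize}
\item[\textbf{(a)}] The point $x$ has rank $n$.
\item[\textbf{(b)}] The point $x$ has rank $n-1$, and $\partial w=\lambda\nu$, where $\lambda>0$ and $\nu$ is the valuation of a side $(\sigma,\{\ell>0\})$.
\end{itemize}
Then $w_s$ lies in the interior of $\sigma$ for all but countably many small $s>0$. In case \textup{(b)} it lies on the given side.
\end{lemma}

\begin{proof}
In case (b), we first rescale $\ell$ and replace the $t_i$ by monomials $ct^a$. We can arrange that $z(t_n)=\ell(z)$, and that $x(t_1),\dots,x(t_{n-1})$ are $\Q$-linearly independent modulo $\Gamma$. Then $\nu(t_n)=1$ and $w_s(t_n)=\lambda s$.

In both cases, for small $s>0$ there is a unique point $z_s$ in the interior of $\sigma$ with $z_s(t)=w_s(t)$. In case (b) it lies on the given side. We show that $z_s=w_s$.

Let $g\in F^\times$. We can write $g^m=ct^ah$ with $m\ge1$, $c\in K^\times$, $a\in\Z^n$ and $x(h)=0$. In case (a) we have $\kappa(x)=k$, so $x(h-c')>0$ for some $c'\in K$ with $v(c')=0$. Hence $z_s(h)=w_s(h)=0$ for small $s$. In case (b), equation \eqref{eq:nu} gives
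\[
z_s(h)=\nu(h)\ell(z_s)=\lambda\nu(h)s=w_s(h)
\]
for small $s$. Either way $z_s(g)=w_s(g)$ for small $s$. In particular, for small $s$ the two valuations agree on the finite set $\mathcal E$ of Theorem \ref{thm:ducros}.

Next let $0\ne a\in\Z^n$, and consider the affine function $s\mapsto a\cdot w_s(t)$. It is not a constant belonging to $\Gamma$. In case (a) this is because its value at $0$ is not in $\Gamma$. In case (b), its value at $0$ lies in $\Gamma$ only if $a=(0,\dots,0,a_n)$, and then its slope is $a_n\lambda\ne0$.

Since $\Gamma$ is countable, the numbers $w_s(t_i)$ are therefore $\Q$-linearly independent modulo $\Gamma$ for all but countably many small $s$. For such $s$, distinct terms of a polynomial in $t$ have distinct valuations. So $z_s$ and $w_s$ restrict to the same Gauss valuation on $K(t)$, and Theorem \ref{thm:ducros} gives $z_s=w_s$.
\end{proof}

\begin{corollary}\label{cor:sides}
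Distinct sides at $x$ define inequivalent valuations on $\kappa(x)$.
\end{corollary}

\begin{proof}
A straight segment from $x$ into the first side is a path $w$ for which $\partial w$ is a positive multiple of the valuation of that side. If the two valuations were equivalent, Lemma \ref{lem:path} would put points of this segment in the interior of the second side. But distinct sides have disjoint interiors.
\end{proof}

\subsection{Finding a free face}

\begin{proposition}\label{prop:free}
Let $X$ be as in Theorem \ref{main}. Every rational complex $\Sigma\subset X^{\an}$ of dimension $n$ has a free $(n-1)$-cell.
\end{proposition}

\begin{proof}
We may take $X$ projective, and we may replace $\Sigma$ by the union of its closed $n$-cells. Put $F=K(X)$, and let $F\subset L(C)$ be a covering family of genus $0$ or of $p$-rank $0$. Suppose that no $(n-1)$-cell is free. Then there are at least two sides at every point of $\Sigma$ of rank $n-1$.

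\medskip
\noindent\emph{Step 1: reduction to a countable field.}
The space $\Sigma$ is second countable, so countably many elements of $F$ separate its points. Choose a countable algebraically closed subfield $K_0\subset K$ over which $X$, the covering family, these elements and the coordinates on all cells are defined. We also require the polytopes to be rational for $v(K_0^\times)$.

For each $g\in K_0(X)^\times$, the description of $z\mapsto z(g)$ as a piecewise rational affine function involves finitely many constants in $\Gamma$. Enlarge $K_0$ so that these constants lie in $v(K_0^\times)$, and repeat countably many times. Over the union, $\Sigma$ embeds in $\Val(K_0(X))$ as a rational complex with the same cells. We replace $K$ by $K_0$, so that the previous subsection applies.

\medskip
\noindent\emph{Step 2: a curve through a point of rank $n$.}
Choose $x_1\in\Sigma$ of rank $n$, and extend it to a valuation on $\overline L(C)$. Let $b$ be its restriction to $\overline L$. The rank grows by at most one in an extension of transcendence degree one, so $b$ has rank $n-1$. By Abhyankar's inequality its residue field is $k$.

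Let $\Omega$ be the completion of $\overline L$ at $b$. By Lemma \ref{lem:tree}, $C_\Omega^{\an}$ is a tree. The morphism $C\to X$ induces a continuous map $\varphi:C_\Omega^{\an}\to X^{\an}$. The set
\[
T=\varphi^{-1}(\Sigma)
\]
is compact. It is nonempty because it contains a point above $x_1$.

\medskip
\noindent\emph{Step 3: at every $y\in T$, at least two components of $C_\Omega^{\an}\smallsetminus\{y\}$ meet $T$.}
We use the local structure of Berkovich curves \cite[Chapter 4]{Be90}, \cite[\S5]{BPR}. There are two branches at a point of type 3. The branches at a point of type 2 correspond to the closed points of its residue curve. In both cases each branch begins with a path in the sense above. At a point of type 2, the valuation $\partial w$ of this path is the order of vanishing at the corresponding closed point. In a tree, different branches at $y$ lie in different components of the complement of $y$.

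Put $x=\varphi(y)$. Since $x$ lies over the generic point of $X$, the point $y$ restricts to a valuation on $L(C)$. This valuation extends both $x$ and $b|_L$, and $L(C)/F$ is finite. Hence $r(x)\ge n-1$.

If $r(x)=n$, then $y$ has type 3. By Lemma \ref{lem:path}(a), both branches at $y$ meet $T$.

Suppose that $r(x)=n-1$. Then $\kappa(x)$ has transcendence degree $1$ over $k$, and $k$ is the residue field of $\Omega$. So $y$ has type 2, and the function field of its residue curve is finite over $\kappa(x)$. Choose two sides at $x$. Their valuations are inequivalent by Corollary \ref{cor:sides}, so they lie below two distinct closed points of the residue curve. By Lemma \ref{lem:path}(b), the two corresponding branches meet $T$.

\medskip
\noindent\emph{Step 4: the maximum principle.}
Fix a root in the tree $C_\Omega^{\an}$. Write $y'\le y$ when $y$ lies on the arc from $y'$ to the root. The sets $\{y':y'\le y\}$ are closed. By compactness and Zorn's lemma, $T$ has a minimal element $y$. Then a component of $C_\Omega^{\an}\smallsetminus\{y\}$ can meet $T$ only if it contains the root. This contradicts Step 3.
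\end{proof}

\section{Homotopy type of the analytification}\label{sec:proofs}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
If a rational complex has an $n$-cell, Proposition \ref{prop:free} provides an elementary collapse. The result is a rational complex with one fewer $n$-cell. Induction proves (i). Part (ii) follows by applying (i) to the complex of Proposition \ref{prop:skeleton}.
\end{proof}

\subsection{Contractibility}

\begin{proof}[Proof of Corollary \ref{cor:abs}]
We may assume $\dim X>0$, so that $X$ is geometrically uniruled.

Suppose first that $K$ is algebraically closed. By Theorem \ref{main}, $X^{\an}$ has the homotopy type of a finite complex of dimension at most $2$. So $H_2(X^{\an},\Z)$ is free and the higher homology vanishes. By Proposition \ref{prop:rational}, $X^{\an}$ is simply connected and $H_2(X^{\an},\Z)$ has rank $0$. Hence $X^{\an}$ is contractible.

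Now let $K$ be arbitrary. By \cite[Theorem 10.1]{Be99}, there is a finite Galois extension $K'/K$ such that the integral cohomology of $X_{K'}^{\an}$ is unchanged by any further extension of non-archimedean fields. So $X_{K'}^{\an}$ is $\Z$-acyclic. The quotient of a finite-dimensional compact Hausdorff $\Z$-acyclic space by a finite group is $\Z$-acyclic; this theorem of Floyd is a special case of \cite{Ol}. Therefore $X^{\an}=X_{K'}^{\an}/\mathrm{Gal}(K'/K)$ is $\Z$-acyclic. It is simply connected by Proposition \ref{prop:rational}, and so it is contractible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rel}]
Choose a dense open $V\subset Y$ over which $f$ is smooth with geometrically connected fibers. Rational chain connectedness specializes in smooth proper families \cite[IV.3.5]{Ko}, so all these fibers are rationally chain connected. By Lemma \ref{lem:open} it suffices to treat the map $\pi:f^{-1}(V)^{\an}\to V^{\an}$.

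This map is proper. Its fiber over $y$ is the analytification of a smooth projective rationally chain connected variety of dimension at most $3$ over $\mathcal H(y)$. That fiber is contractible by Corollary \ref{cor:abs}. Proper base change gives $R\pi_*\pi^*\mathcal L=\mathcal L$ for every local system $\mathcal L$ on $V^{\an}$.

A torsor under a discrete group on the source is trivial on each fiber. By properness it is then trivial over a neighborhood of each point of $V^{\an}$. Since the fibers are connected, it descends uniquely to $V^{\an}$. By Whitehead's theorem, $\pi$ is a homotopy equivalence.
\end{proof}

\begin{remark}\label{rem:four}
Let $X$ be smooth, projective and rationally chain connected of dimension $n\ge4$, over an algebraically closed $K$. The same arguments show that $X^{\an}$ is simply connected, and that its reduced integral homology is finite and lies in degrees $2,\dots,n-2$. For a fourfold, the only possible obstruction to contractibility is thus the finite group $H_2(X^{\an},\Z)$. Our method does not show that this group vanishes, because Lemma \ref{lem:path} applies only to cells of dimension $n$.
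\end{remark}

\subsection{Quotients of powers of an elliptic curve}

\begin{proof}[Proof of Corollary \ref{cor:quot}]
Suppose that $s\in G$ is a reflection. The image $E'$ of $s-1$ on $E^n$ is an elliptic curve. The map $s$ preserves every coset of $E'$ and acts on it by an involution of the form $z\mapsto c-z$. So $E^n/\langle s\rangle$ is covered by rational curves, and so is $E^n/G$.

Suppose instead that $G$ contains no reflection. Since $j(E)$ is transcendental over $\mathbb F_p$, we can embed the ground field in an algebraically closed non-archimedean field $K$ with $v(j(E))<0$. Over $K$ the curve $E$ is a Tate curve $\mathbb G_m/q^\Z$. The Gauss points of $\mathbb G_m^n$ descend to the skeleton
\[
S=\R^n/v(q)\Z^n\subset(E^n)^{\an}.
\]
This is a rational complex on which $G$ acts linearly. By Lemma \ref{lem:descent}, $S/G$ is an $n$-dimensional rational complex in $(E^n/G)^{\an}$.

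Every nontrivial element of $G$ has a fixed locus of codimension at least $2$ in $S$. So $S/G$ is a manifold without boundary near a general point of each $(n-1)$-cell, and no such cell is free. By Proposition \ref{prop:free}, $E^n/G$ is not uniruled over $K$. Hence it is not uniruled over the original field.
\end{proof}

The proof also shows that $E^n/G$ is not covered by curves of $p$-rank zero when $G$ contains no reflection.

\begin{example}\label{ex}
Let $n\ge5$ be odd. Let $G$ be the product of $\{\pm1\}$ with the alternating group on $n+1$ letters, acting on the vectors of sum zero in $\Z^{n+1}$.

An even permutation $h$ has determinant $1$, so it is not a reflection. If $-h$ were a reflection, then $h$ would be a product of $n-1$ disjoint transpositions, which is impossible for $n\ge5$. So $E^n/G$ is not uniruled, for every $p$ and every $E$ as in Corollary \ref{cor:quot}.

On the other hand, the alternating group has no nonzero invariants in $\bigwedge^i\Q^n$ for $0<i<n$, and $-1$ acts nontrivially on $\bigwedge^n\Q^n$. So $(E^n/G)^{\an}$, which retracts onto $S/G$, has the rational homology of a point. The obstruction to uniruledness is the fundamental class of $S/G$ modulo $2$.
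\end{example}

\end{document}
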